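\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,top=3cm,bottom=3cm,right=2.5cm]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Bd}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\id}{id}
\let\phi\varphi

\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Classification of concave holomorphic fillings]{The classification of concave holomorphic fillings of contact $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
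\keywords{Pseudoconcave complex surface, concave filling, h-principle, K\"ahler structure}
\subjclass[2020]{32Q55, 32Q60, 32V40, 57R17}

\begin{document}

\begin{abstract}
We prove that complex structures with strictly pseudoconcave boundary on a compact $4$-manifold satisfy the parametric h-principle, whatever the contact structure on the boundary, and that the K\"ahler ones are classified up to deformation by their symplectic forms. In particular, the $4$-ball carries exactly one such complex structure up to deformation. Moreover, every closed symplectic $4$-manifold is K\"ahler outside an arbitrarily small ball with strictly pseudoconvex boundary.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KZ17}, Kasuya and Zuddas found a complex structure on $B^4$ whose boundary is a strictly pseudoconcave overtwisted $3$-sphere. Their ball lies in one of the non-K\"ahler complex surfaces diffeomorphic to $\R^4$ that they had constructed with Di Scala \cite{DKZ17}. Later, by attaching holomorphic handles, they showed that every closed connected contact $3$-manifold has concave holomorphic fillings, both K\"ahler and non-K\"ahler, and that any two such manifolds are complex cobordant \cite{KZ20}.

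Here we classify all these fillings and cobordisms up to deformation. In fact, we determine the weak homotopy type of the space that they form, and we describe their relation to concave symplectic fillings.

Throughout, $X$ is a compact connected oriented smooth $4$-manifold. Its boundary is divided into two unions of components, $\Bd X=\Bd_-X\sqcup\Bd_+X$, and we assume that $\Bd_-X\neq\emptyset$. Fillings correspond to the case $\Bd_+X=\emptyset$. Almost complex structures and symplectic forms are smooth up to the boundary and induce the given orientation. A complex structure is an almost complex structure with vanishing Nijenhuis tensor (see also Remark \ref{extend}). All spaces have the $C^\infty$ topology.

\begin{definition}
An almost complex structure $J$ on $X$ is {\sl admissible} if $\Bd_-X$ is strictly pseudoconcave and $\Bd_+X$ is strictly pseudoconvex. Equivalently, the oriented plane field $\xi_J=T\Bd X\cap JT\Bd X$ is a negative contact structure on $\Bd_-X$ and a positive one on $\Bd_+X$. Two admissible complex structures are {\sl deformation equivalent} if they are joined by a path of admissible complex structures.
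\end{definition}

Let $\xi$ be any oriented contact structure on $\Bd X$ with these signs. We consider four spaces:
\begin{itemize}
\item $\cA(X,\xi)$, the almost complex structures $J$ with $\xi_J=\xi$;
\item $\cC(X,\xi)$, the integrable elements of $\cA(X,\xi)$;
\item $\cS(X,\xi)$, the symplectic forms on $X$ that are positive on $\xi$;
\item $\cK(X,\xi)$, the K\"ahler structures $(\omega,J)$ with $J\in\cC(X,\xi)$.
\end{itemize}
The elements of $\cS(X,\xi)$ are the weak symplectic cobordism structures. They include all symplectic caps and cobordisms with the given contact type boundary.

\begin{theorem*}
For all $X$ and $\xi$ as above, the following hold.
\begin{enumerate}
\item The inclusion $\cC(X,\xi)\to\cA(X,\xi)$ is a weak homotopy equivalence.
\item The map $\cK(X,\xi)\to\cS(X,\xi)$, $(\omega,J)\mapsto\omega$, is a weak homotopy equivalence.
\item Let $\omega\in\cS(X,\xi)$, and let $U\subset X$ be an open set meeting $\Bd_-X$. Then there are an embedding $e\colon X\to X$ and a complex structure $J$ on $e(X)$ for which $\omega$ itself is a K\"ahler form. The embedding is joined to the identity by embeddings that fix $X-U$ pointwise, and $e^*J$ is admissible, with contact structure isotopic to $\xi$.
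\end{enumerate}
\end{theorem*}

Thus, as soon as one boundary component is concave, integrability imposes no homotopical restriction. No overtwistedness is assumed: the theorem applies just as well to the standard tight $3$-sphere. When the boundary is overtwisted, the contact structure disappears from the classification too.

\begin{corollary}\label{ot}
Suppose that $\Bd_+X=\emptyset$. The deformation classes of admissible complex structures on $X$ that are overtwisted on every boundary component correspond bijectively to the homotopy classes of almost complex structures on $X$. Every complex structure on $B^4$ with strictly pseudoconcave boundary is deformation equivalent to that of \cite{KZ17}, and for its contact structure $\xi$ the space $\cC(B^4,\xi)$ is weakly equivalent to $\Omega^4S^2$.
\end{corollary}

\begin{corollary}\label{closed}
Let $(Y,\omega)$ be a closed connected symplectic $4$-manifold. Every non-empty open subset of $Y$ contains a smooth $4$-ball $B$ such that $\omega$ is a K\"ahler form on $Y-\Int B$, for a complex structure whose boundary is a strictly pseudoconcave standard contact $3$-sphere.
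\end{corollary}

\begin{corollary}\label{puncture}
Let $J_0$ and $J_1$ be complex structures on a closed connected $4$-manifold $Y$ that are homotopic as almost complex structures. If $B$ is a small enough round ball in a chart, then $J_0$ and $J_1$ are deformation equivalent on $Y-\Int B$. If they have a common K\"ahler form, the deformation can be taken through K\"ahler structures.
\end{corollary}

Neither of the last two statements holds without removing the ball. Every finitely presented group is the fundamental group of a closed symplectic $4$-manifold (Gompf \cite{Go95}), and there are symplectomorphic surfaces of general type that are not deformation equivalent (Manetti \cite{Ma01}, Catanese \cite{Ca09}).

The proof of the theorem has two steps. In dimension four, integrability is an underdetermined elliptic equation, even among the structures compatible with a given $2$-form. We add to it a term supported in a fine net of tiny balls. The modified equation turns out to have a canonical $C^0$-small solution, however large the original Nijenhuis tensor is. This gives a structure that is integrable outside the balls. Then we push the concave boundary into $X$ along a thin pseudoconvex tube, which swallows the balls one after another. Both steps work in families, and the first one does nothing to a structure that is already integrable.

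The phenomenon is special to complex dimension two. In higher dimensions a strictly pseudoconcave boundary can be filled in by Rossi's theorem \cite{Ro65}, and so it cannot be overtwisted, as is observed in \cite{KZ17}.

When no condition is imposed at the ends, every almost complex structure on an open $4$-manifold is homotopic to an integrable one, by work of Gromov and Landweber \cite{La74}. A recent preprint of Qian and Tang \cite{QT26} treats all dimensions. These results give no control of the Levi form. Gompf \cite{Go13} obtained pseudoconcave structures on many specific $4$-manifolds by removing Stein domains from closed surfaces, so that their boundaries are Stein fillable.

On the symplectic side, every closed contact $3$-manifold has caps, by Etnyre and Honda \cite{EH02} and Gay \cite{Ga02}. Eliashberg and Murphy \cite{EM23} proved an existence h-principle for symplectic cobordisms with overtwisted concave end and non-empty convex end, the latter being overtwisted too in dimension four. Part (2) of our theorem is a concave counterpart of the correspondence between Stein and Weinstein structures of Cieliebak and Eliashberg \cite{CE12}.

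Several ingredients of the proof have precedents. Reducing an h-principle to finitely many holes and then connecting them goes back to Eliashberg \cite{El89}, and Lohkamp \cite{Lo94} used fine nets of balls to solve curvature inequalities. The gain of coercivity from many small obstacles is the crushed ice effect of Rauch and Taylor \cite{RT75}. Seeking a solution in the range of the adjoint is usual for underdetermined equations, as in Corvino \cite{Co00}. By a different method, Evans \cite{Ev12} made the Nijenhuis tensor small in $L^2$ on rational symplectic manifolds. Our tube is an explicit parametric substitute for Eliashberg's pseudoconvex handles of index zero and one \cite{El90}.

In Section \ref{nij} we linearize the integrability equation. In Section \ref{perf} we solve it outside a net of balls, and in Section \ref{tube} we construct the tube. Section \ref{final} combines the two constructions and proves the theorem and its corollaries.

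\section{The Nijenhuis tensor}\label{nij}

We fix a Riemannian metric $g$ on a closed $4$-manifold containing $X$, with Levi-Civita connection $\nabla$, distance $d$ and open balls $B(p,a)$. Norms, orthogonal projections and formal adjoints on $X$ refer to $g$, and subbundles of tensor bundles carry the projected connections. The closed ball of radius $a$ in $\R^4$ is denoted by $B^4(a)$, and $B^4=B^4(1)$.

By a {\sl pair} $(\omega,J)$ we mean a $2$-form and an almost complex structure such that $\omega(\cdot,J\cdot)$ is a Riemannian metric. We do not assume that $\omega$ is closed. A {\sl family} is always parametrized by $s\in K$, where $K$ is a closed Euclidean ball, possibly a point, and is continuous in the $C^\infty$ topology. We often omit $s$.

To a pair we associate two vector bundles. The first, $E_J$, consists of the endomorphisms $u$ of $TX$ that anticommute with $J$ and are symmetric with respect to $\omega(\cdot,J\cdot)$. As is well known, $u\mapsto Je^u$ is a bijection from the sections of $E_J$ to the almost complex structures compatible with $\omega$.

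The second, $F_J\subset\Lambda^2T^*X\otimes TX$, consists of the forms $B$ such that $B(Jx,y)=-JB(x,y)$. Evaluation on a complex basis identifies its fiber with the tangent space, so it has rank four. The Nijenhuis tensor
\begin{equation}\label{N}
N(J)(x,y)=(\nabla_{Jx}J)y-(\nabla_{Jy}J)x-J(\nabla_xJ)y+J(\nabla_yJ)x
\end{equation}
is a section of $F_J$. Let $\pi_J$ be the orthogonal projection onto $F_J$. By continuity, it is injective on $F_{Je^u}$ when $|u|$ is small, uniformly in any family. For such $u$, the tensors $N(Je^u)$ and $\pi_JN(Je^u)$ have the same zeros.

By \eqref{N}, we can write
\begin{equation}\label{expansion}
\pi_JN(Je^u)=N(J)+Du+Q(u),\qquad Q(u)=q_1(u)\nabla u+q_0(u).
\end{equation}
Here $D$ is a first order linear differential operator from $E_J$ to $F_J$, and $q_1$, $q_0$ are smooth fiber-preserving maps with $q_1(u)=O(|u|)$ and $q_0(u)=O(|u|^2)$.

\begin{lemma}\label{symbol}
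The symbol $\sigma(\theta)\colon E_J\to F_J$ of $D$ is surjective for every real covector $\theta\neq0$.
\end{lemma}

\begin{proof}
Substituting $\theta\otimes Ju$ for $\nabla J$ in \eqref{N}, we get
$$(\sigma(\theta)u)(x,y)=\theta(Jx)Juy-\theta(Jy)Jux+\theta(x)uy-\theta(y)ux.$$
Choose a complex basis $e_1,e_2$ with $\theta(e_1)=1$ and $\theta(Je_1)=\theta(e_2)=\theta(Je_2)=0$. Then $(\sigma(\theta)u)(e_1,e_2)=ue_2$. In unitary coordinates, $E_J$ consists of the maps $z\mapsto S\bar z$ with $S$ a complex symmetric matrix. Hence $ue_2$ can be any vector.
\end{proof}

\begin{lemma}\label{boundary}
For every family of pairs $(\omega_s,J_s)$ there is a family of sections $u_s$ of $E_{J_s}$ such that $u_s$ and $N(J_se^{u_s})$ vanish along $\Bd X$. If $J_s$ is integrable, then $u_s=0$.
\end{lemma}

\begin{proof}
Let $\beta$ be a defining function of $\Bd X$, and put $\sigma=\sigma(d\beta)$. Near $\Bd X$ set
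$$u=-\beta\,\sigma^*(\sigma\sigma^*)^{-1}N(J),$$
and extend it to $X$ by a fixed cutoff function. Along $\Bd X$ we have $u=0$, $Du=-N(J)$ and $Q(u)=0$, so the claim follows from \eqref{expansion}.
\end{proof}

\section{The perforated complex surface}\label{perf}

For each small $\delta>0$, choose a maximal set of points $p_1,\dots,p_n\in X$ having distance at least $\delta$ from each other and from $\Bd X$. The balls $B(p_i,3\delta)$ cover $X$, their multiplicity is bounded independently of $\delta$, and $n=O(\delta^{-4})$.

\begin{proposition}\label{holes}
Let $(\omega_s,J_s)$ be a family of pairs with $N(J_s)=0$ along $\Bd X$, and let $0<r<1/4$. There is a constant $C$ such that, for every small enough $\delta$, there is a family of sections $u_s$ of $E_{J_s}$ with the following properties:
\begin{enumerate}
\item $N(J_se^{u_s})=0$ outside the balls $B(p_i,r\delta)$;
\item $u_s=0$ whenever $J_s$ is integrable;
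\item $|u_s|\leq C\delta$ and $|\nabla u_s|\leq C$ on $X$;
\item $|\nabla u_s|\leq C\delta$ along $\Bd X$.
\end{enumerate}
\end{proposition}

In this section, constants may depend on the family and on $r$, but not on $s$ or $\delta$.

Fix a smooth function $\chi_0\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and supported in $[0,1)$. We put
$$\chi=\sum_i\chi_0\left(\frac{d(p_i,\cdot)}{r\delta}\right),\qquad L=\delta^2DD^*+\chi .$$
The operator $L$ acts on sections of $F_J$, and it is strongly elliptic by Lemma \ref{symbol}. We use the rescaled H\"older norms
$$|v|_{k,x}=\sum_{j=0}^k\delta^j\sup|\nabla^jv|+\delta^{k+1/2}[\nabla^kv]_{1/2},\qquad |v|_k=\sup_{x\in X}|v|_{k,x},$$
where, in the first formula, the suprema and the H\"older seminorm are taken on $B(x,\delta)\cap X$. The $L^2$ norm on $(X,g)$ is denoted by $\|\cdot\|$.

\begin{lemma}\label{inverse}
There are $C,\mu>0$ such that the following holds for small $\delta$. For every section $f$ of $F_J$ of class $C^{0,1/2}$, the Dirichlet problem $Lv=f$, $v_{|\Bd X}=0$ has a unique solution of class $C^{2,1/2}$, and
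\begin{equation}\label{decay}
|v|_{2,x}\leq C\sup_{y\in X}e^{-\mu d(x,y)/\delta}\,|f|_{0,y}\qquad\text{for all }x\in X.
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in H^1_0(X;F_J)$. Since $D^*$ has injective symbol, G\aa rding's inequality gives
$$\|\nabla v\|^2\leq C(\|D^*v\|^2+\|v\|^2).$$
On the other hand, by rescaling the Poincar\'e inequality, every function $h$ of class $H^1$ satisfies
$$\int_{B(p_i,3\delta)}h^2\leq C\delta^2\int_{B(p_i,3\delta)}|dh|^2+C\int_{B(p_i,r\delta/2)}h^2.$$
We apply this to $h=|v|$, extended by zero outside $X$, and sum over $i$. It follows that
$$\|v\|^2\leq C\delta^2\|\nabla v\|^2+C\|\sqrt\chi\,v\|^2\leq C'\big(\delta^2\|D^*v\|^2+\|\sqrt\chi\,v\|^2\big)+C'\delta^2\|v\|^2.$$
For small $\delta$, the last term can be absorbed on the left. Using G\aa rding's inequality once more, we find $c>0$ such that
\begin{equation}\label{coercive}
\delta^2\|D^*v\|^2+\|\sqrt\chi\,v\|^2\geq c\,\big(\|v\|^2+\delta^2\|\nabla v\|^2\big).
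\end{equation}
By the Lax--Milgram lemma, the Dirichlet problem has a unique weak solution $v$.

Schauder theory for strongly elliptic systems, in the interior and at the boundary (see \cite{ADN64} and \cite[Chapter 6]{Mo66}), shows that $v\in C^{2,1/2}$ and that
\begin{equation}\label{schauder}
|v|_{2,x}\leq C\Big(\sup_{d(x,y)\leq2\delta}|f|_{0,y}+\delta^{-2}\|v\|_{L^2(B(x,2\delta)\cap X)}\Big).
\end{equation}
The constant is uniform because, after dilating $B(x,2\delta)$ by $\delta^{-1}$, the operator $L$ is uniformly strongly elliptic, and its coefficients and the boundary are uniformly bounded in every $C^k$.

We bound the last term by Agmon's method of exponential weights \cite{Ag82}. The Lipschitz function $\psi=e^{-2\mu d(x,\cdot)/\delta}$ satisfies $\delta|d\psi|\leq2\mu\psi$. The commutator $[D^*,\psi]$ is a bundle map of norm at most $C|d\psi|$, and pointwise
$$\langle D^*v,D^*(\psi^2v)\rangle=|D^*(\psi v)|^2-|[D^*,\psi]v|^2.$$
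Applying \eqref{coercive} to $\psi v$, we obtain
$$\int_X\langle\psi f,\psi v\rangle=\delta^2\|D^*(\psi v)\|^2+\|\sqrt\chi\,\psi v\|^2-\delta^2\|[D^*,\psi]v\|^2\geq(c-C\mu^2)\|\psi v\|^2.$$
Fix $\mu$ so that $C\mu^2\leq c/2$. Balls of radius $a$ have volume at most $Ca^4$, and so $\|\psi^{1/2}\|\leq C\delta^2$. Therefore
$$\|\psi v\|\leq C\|\psi f\|\leq C\delta^2\sup_X\psi^{1/2}|f|.$$
Since $\psi\geq e^{-4\mu}$ on $B(x,2\delta)$, this and \eqref{schauder} give \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holes}]
We look for $u$ of the form $u=\delta^2D^*v$, where $v$ vanishes on $\Bd X$ and solves
\begin{equation}\label{penalized}
\pi_JN(Je^u)+\chi v=0.
\end{equation}
By \eqref{expansion}, this means that $v$ is a fixed point of
$$\mathcal T(v)=-L^{-1}\big(N(J)+Q(\delta^2D^*v)\big).$$
From the definition of the norms we have
\begin{equation}\label{uv}
|\delta^2D^*v|_{1,x}\leq C\delta\,|v|_{2,x},
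\end{equation}
and, whenever $|u|_1,|u'|_1\leq1$,
$$|Q(u)-Q(u')|_0\leq C\delta^{-1}(|u|_1+|u'|_1)\,|u-u'|_1.$$
By Lemma \ref{inverse}, there is $R>0$ independent of $s$ and $\delta$ such that $|\mathcal T(0)|_2\leq R/2$. For small $\delta$, the two inequalities above show that $\mathcal T$ has Lipschitz constant at most $CR\delta\leq1/2$ on the ball $\{|v|_2\leq R\}$. Hence it has a unique fixed point $v$ in this ball.

The corresponding $u$ satisfies $|u|_1\leq C\delta$, which gives (3), and $|Q(u)|_0\leq C\delta$. Since $u$ is small, \eqref{penalized} implies (1). If $N(J)=0$, then $\mathcal T(0)=0$, and (2) follows by uniqueness.

Now let $x\in\Bd X$. As $N(J)$ vanishes at $x$, we have
$$|N(J)+Q(u)|_{0,y}\leq C(\delta+d(x,y))\qquad\text{for all }y\in X.$$
Then \eqref{decay} gives $|v|_{2,x}\leq C\delta$, and \eqref{uv} gives $|u|_{1,x}\leq C\delta^2$. This proves (4).

It remains to check smoothness and continuity in $s$, for a fixed small $\delta$. For $s$ near $s_0$, we identify $F_{J_s}$ with $F_{J_{s_0}}$ by orthogonal projection. The contractions depend continuously on $s$, so $v_s$ is continuous in $C^{2,1/2}$. Next, we regard \eqref{penalized} as the linear Dirichlet problem
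$$\delta^2(D+q_1(u)\nabla)D^*v=-N(J)-q_0(u)-\chi v,$$
which is strongly elliptic because $u$ is small. If $v\in C^{k,1/2}$ with $k\geq2$, then the coefficients and the right hand side are in $C^{k-1,1/2}$, and so $v\in C^{k+1,1/2}$. By induction, $v_s$ is smooth up to the boundary and bounded in every $C^k$ uniformly in $s$. By interpolation, it is continuous in the $C^\infty$ topology.
\end{proof}

\section{The pseudoconvex tube}\label{tube}

In this section we remove the balls by an isotopy of the concave boundary. An almost complex structure $J$ on a subset of $\R^4$ is regarded as a matrix-valued function, and $|J|$ and $|dJ|$ are the Euclidean operator norms of its value and of its derivative.

\begin{proposition}\label{engulf}
For every $A\geq2$ there is $\ell=\ell(A)>1$ with the following property. Let $J_s$ be a family of admissible almost complex structures on $X$, integrable near a point $p\in\Bd_-X$, and let $U$ be a connected open neighborhood of $p$. Let $\theta_1,\dots,\theta_n\colon B^4(\ell)\to U\cap\Int X$ be orientation-preserving embeddings with disjoint images, such that
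$$|\theta_i^*J_s|\leq A,\qquad|d(\theta_i^*J_s)|\leq1/\ell .$$
Then there is a family of smooth isotopies of embeddings $e_{s,t}\colon X\to X$, $t\in[0,1]$, fixing $X-U$ pointwise, such that $e_{s,0}=\id$, every $e_{s,t}^*J_s$ is admissible, and $e_{s,1}(X)$ is disjoint from all the balls $\theta_i(B^4)$.
\end{proposition}

We first describe a model. On $\C^2$, with coordinates $(z,w)$ and standard complex structure $J_{\rm st}$, we put $x=\operatorname{Re}z\in\R$ and $y=(\operatorname{Im}z,w)\in\R^3$.

Choose a smooth $\eta\colon\R\to[0,1]$ that vanishes for $x\leq-1/4$ and satisfies $\eta(x)+\eta(-x)=1$. Let $b$ be the solution of $b''=2\eta$ that vanishes for $x\leq-1/4$, and put $a(x)=x^2-b(x)$. Both functions are convex, $b$ is non-decreasing, and $a$ is non-increasing. For $x\geq1/4$ we have $a=-c$ and $b=x^2+c$, with a constant $0\leq c\leq1/4$. For $t\geq0$ we define
$$G_t(x,y)=a(x)+b(x-t)+|y|^2.$$
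These convex functions have the following properties:
\begin{itemize}
\item $G_0=x^2+|y|^2$, and $G_t\leq G_0$ with equality for $x\leq-1/4$;
\item $G_t=|y|^2-c$ for $1/4\leq x\leq t-1/4$;
\item $G_t=(x-t)^2+|y|^2$ for $x\geq t+1/4$;
\item $G_t\geq|y|^2-1/4$, and all positive values of $G_t$ are regular.
\end{itemize}
So $\{G_t\leq1\}$ is obtained by stretching the unit ball along the $x$-axis. On this set we have $-2\leq a'(x)\leq0\leq b'(x-t)\leq2$, and hence $|dG_t|\leq3$.

\begin{lemma}\label{convex}
For every $A\geq1$ there is $\epsilon(A)>0$ such that, for all $t$ and every almost complex structure $J$, the boundary of $\{G_t\leq1\}$ is strictly pseudoconvex at each point where $|J|\leq A$ and $|dJ|\leq\epsilon(A)$.
\end{lemma}

\begin{proof}
Put $G=G_t$ and $d^{\C}G=dG\circ J$. For a unit vector $v$,
$$-dd^{\C}G(v,Jv)=\Hess G(v,v)+\Hess G(Jv,Jv)-dG\big((\partial_vJ)Jv-(\partial_{Jv}J)v\big).$$
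The sum of the Hessian terms is at least $2|dy(v)|^2+2|dy(Jv)|^2$. This is positive, since $v$ and $Jv$ cannot both be parallel to the $x$-axis. By compactness, it has a positive lower bound depending only on $A$. The last term has absolute value at most $6A|dJ|$.
\end{proof}

We call $J$ {\sl slowly varying} if at each point these two inequalities hold for some $A$, which may depend on the point. For $T>0$ we put
$$Z_T=\{-1/2<x<T+2,\ |y|<2\}-\Int B^4,$$
a manifold with boundary $Z_T\cap S^3$. We want to embed $Z_T$ in $X$ so that the structures $J_s$ become slowly varying. The next lemma provides the beginning of this embedding. It uses Pinchuk's scaling method, in its almost complex form \cite{GS06}.

\begin{lemma}\label{chart}
Let $J_s$ and $p$ be as in Proposition \ref{engulf}, let $V$ be a neighborhood of $p$, and let $P$ be the closure of some $Z_T$. There is a family of diffeomorphisms $f_s$ of $X$, supported in $V$, with the following property. For every $\epsilon>0$ there is an orientation-preserving diffeomorphism $\phi$ from a neighborhood of $P$ in $\C^2-\Int B^4$ onto an open subset of $V$, such that all the structures $\phi^*f_s^*J_s$ are $\epsilon$-close to $J_{\rm st}$ in $C^1(P)$.
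\end{lemma}

\begin{proof}
Let $\beta$ be a defining function of $\Bd X$, positive in $\Int X$ and extended across the boundary. As $K$ is contractible, there is a family of coordinates $(z,w)=(z_1,z_2)$ centered at $p$ such that $J_s=J_{\rm st}$ and $d\beta=d\operatorname{Re}z$ at $p$.

The $(0,1)$-vectors of $J_s$ are spanned by fields $\partial/\partial\bar z_j+\sum_ka_{jk}\,\partial/\partial z_k$ with $a_{jk}(0)=0$. The vanishing of $N(J_s)$ at $p$ says that the linear part of $\sum_ja_{jk}\,d\bar z_j$ is $\bar\partial$-closed. So it equals $\bar\partial h_k$, where $h_k$ is a homogeneous quadratic polynomial in the $z_j$ and $\bar z_j$ that can be chosen to depend linearly on it. After replacing $z_k$ with $z_k-h_k$, we have
\begin{equation}\label{normal}
J_s=J_{\rm st}+O(|z|^2+|w|^2).
\end{equation}

Give $z$ weight two and $w$ weight one. Then $\beta=\operatorname{Re}(z+c_1w^2)+c_2|w|^2+H$, where the Taylor series of the real function $H$ has only terms of weight at least three. By \eqref{normal} and strict pseudoconcavity, $c_2>0$. The substitution $(z,w)\mapsto(z+c_1w^2,\sqrt{c_2}\,w)$ preserves \eqref{normal}, so we may assume that $c_1=0$ and $c_2=1$.

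Let $M_\lambda(z,w)=(\lambda^2z,\lambda w)$. By \eqref{normal}, $M_\lambda^*J_s-J_{\rm st}=O(\lambda)$ in $C^1$ on bounded sets as $\lambda\to0$. We make a last change of coordinates, $(z,w)\mapsto(z+H,w)$. Its conjugate by $M_\lambda$ tends to the identity in $C^\infty$ on compact sets. Hence, in the resulting chart $k_s$ we still have $M_\lambda^*J_s\to J_{\rm st}$ in $C^1$, uniformly in $s$, and now $X$ is given exactly by
$$\operatorname{Re}z+|w|^2\geq0.$$

The charts $k_s$ depend continuously on $s\in K$. By the parametric isotopy extension theorem \cite{Ce61}, there is a family $f_s$ supported in $V$ such that $k_s\circ f_s=k_0$ on a fixed neighborhood of $p$. Finally, the Cayley transform
$$\gamma(z,w)=\left(\frac{z-1}{z+1},\frac{w}{z+1}\right)$$
is a holomorphic embedding near $P$, and it pulls $\operatorname{Re}z+|w|^2$ back to $(|z|^2+|w|^2-1)/|z+1|^2$. Thus we can take $\phi=k_0^{-1}\circ M_\lambda\circ\gamma$ with $\lambda$ small.
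\end{proof}

\begin{proof}[Proof of Proposition \ref{engulf}]
{\sl Step 1: tubes of variable radius.} Let $\rho$ be a positive function of one variable, and let $\tau$ solve $\tau'=\rho(\tau)$, $\tau(0)=0$. The embedding
$$R(x,y)=\big(\tau(x),\,\rho(\tau(x))\,y\big)$$
takes the cylinder $|y|<2$ to the tube $|y|<2\rho(x)$. Its differential is $\rho(\tau)S$, where
$$S=\begin{pmatrix}1&0\\ \rho'(\tau)y&I\end{pmatrix}.$$
The scalar factor cancels in $R^*J=S^{-1}(J\circ R)S$. Put $\nu=|\rho'|+\rho|\rho''|$. Where $\nu\leq1$ and $|y|<2$, we have $|S^{\pm1}|\leq3$ and $|dS|\leq2\nu$. Therefore
$$|R^*J|\leq9|J|,\qquad|d(R^*J)|\leq C_0(\nu|J|+\rho|dJ|),$$
with a universal constant $C_0$, the right hand sides being evaluated at the image point. So for every $A'\geq1$ there is $\kappa(A')\in(0,1)$ such that $R^*J$ is slowly varying wherever
\begin{equation}\label{slow}
|J|\leq A',\qquad\nu\leq\kappa(A'),\qquad\rho|dJ|\leq\kappa(A').
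\end{equation}

There is $\Lambda\geq1$, depending only on $A$, such that any two numbers in $(0,2]$ are joined over an interval of length $\Lambda$ by a monotone function $\rho$, constant near the ends, with $\nu\leq\kappa(A)$. Indeed, rescaling a fixed step function gives $\nu=O(\Lambda^{-1})$. We call such a function a {\sl transition}, and we set
$$\ell=\max\{\Lambda+8,\ 2/\kappa(A)\}.$$

{\sl Step 2: the embedding.} We may assume $n\geq1$. Apply Lemma \ref{chart} to the closure $P$ of $Z_{\Lambda+2}$, with $\epsilon=\kappa(A)$ and with $V\subset U$ disjoint from the images of the $\theta_i$. It is enough to find a single isotopy $e_t$ that works for all the structures $f_s^*J_s$, because then $e_{s,t}=f_s\circ e_t\circ f_s^{-1}$ works for $J_s$. So we rename $f_s^*J_s$ as $J_s$.

Place disjoint translates of $B^4(\ell)$ to the right of $P$, with centers $x_1<\dots<x_n$ on the $x$-axis, and regard $\theta_i$ as defined on the $i$-th of them. The complement in $U\cap\Int X$ of $\phi(P)$ and of the images of the $\theta_i$ is connected, since each of these sets has a connected collared frontier. Hence we can extend $\phi$ and the $\theta_i$ over the intermediate segments of the axis, by disjoint embedded arcs in this complement. All the given maps preserve orientation, so their normal framings extend along the arcs. By the tubular neighborhood theorem, we obtain an embedding $\Phi$ into $U$ of a neighborhood, in $\C^2-\Int B^4$, of the union of $P$, the balls and the segments. It agrees with $\phi$ on $P$ and with $\theta_i$ on the $i$-th ball.

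For a small $\rho_0>0$, define $\rho$ as follows. We put $\rho=1$ for $x\leq2$, and $\rho=2$ on each $[x_i-2,x_i+2]$. On the adjacent intervals of length $\Lambda$ we use transitions to the value $\rho_0$. Elsewhere $\rho=\rho_0$. Define $T$ by $\tau(T)=x_n+\Lambda+2$. The map $R$ is the identity for $x\leq2$, and the parts of the tube $R(Z_T)$ where $\rho\neq\rho_0$ lie in $P$ or in the balls. So, if $\rho_0$ is small, the embedding
$$\Psi=\Phi\circ R\colon Z_T\to U$$
is defined.

We claim that every $\Psi^*J_s$ is slowly varying. In $P$ and in the balls, $\Phi^*J_s$ satisfies \eqref{slow} with $A'=A$, by the choices of $\epsilon$, $\Lambda$ and $\ell$. On a fixed compact neighborhood of the segments, $|\Phi^*J_s|$ and $|d(\Phi^*J_s)|$ are bounded by some $A'$ independent of $s$ and $\rho_0$. Along the segments $\rho=\rho_0$ and $\nu=0$, so \eqref{slow} holds there too once $\rho_0$ is small. This proves the claim.

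{\sl Step 3: the isotopy.} For $0\leq t\leq T$, consider on $\R^4$ the vector field
$$-\zeta(G_t)\,\frac{\partial G_t}{\partial t}\,\frac{\operatorname{grad}G_t}{|\operatorname{grad}G_t|^2},$$
where $\zeta$ is supported in $(1/2,3/2)$ and $\zeta(1)=1$. It has compact support in the cylinder $\{-1/2<x<T+2,\ |y|<2\}$. Its flow takes $\{G_0\geq1\}$ onto $\{G_t\geq1\}$, which is a subset of $\{G_0\geq1\}$. Hence it restricts to an isotopy of embeddings of $Z_T$ into itself.

Transporting this isotopy by $\Psi$ and extending it by the identity, we get embeddings $e_t\colon X\to X$ with
$$e_t(X)=X-\Psi(Z_T\cap\{G_t<1\}).$$
By Lemma \ref{convex}, the moving part of the boundary is strictly pseudoconcave for every $J_s$. So $e_t^*J_s$ is admissible. At time $T$ the removed set contains $\Psi(Z_T\cap\{1/4\leq x\leq T-1/4,\ |y|<1\})$. In particular it contains each $\Phi(\{|x-x_i|\leq2,\ |y|<2\})$, and hence each $\theta_i(B^4)$. Rescaling time to $[0,1]$ finishes the proof.
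\end{proof}

\section{The key Lemma and the proofs of the main results}\label{final}

Parts (1) and (2) of the Main Theorem both come from the next statement.

\begin{lemma}\label{key}
Let $(\omega_s,J_s)$ be a family of pairs with $J_s$ admissible. There is a homotopy of pairs $(\omega_{s,t},J_{s,t})$, $t\in[0,1]$, starting at this family, such that:
\begin{enumerate}
\item every $J_{s,t}$ is admissible, and every $J_{s,1}$ is integrable;
\item $\omega_{s,t}$ is the pull-back of $\omega_s$ by an embedding $X\to X$;
\item if $J_s$ is integrable, then $J_{s,t}$ is its pull-back by the same embedding.
\end{enumerate}
If all the $J_s$ induce the same contact structure $\xi$, then the $J_{s,t}$ can be taken to induce $\xi$.
\end{lemma}

\begin{proof}
First we perform the homotopy $J_se^{tu_s}$, with $u_s$ given by Lemma \ref{boundary}. It is constant along $\Bd X$, and so it preserves admissibility. Thus we may assume that $N(J_s)=0$ along $\Bd X$.

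Now we choose the constants, in the following order. Put $A=1+2\sup_{s,X}|J_s|$. Let $\ell=\ell(A)$ be given by Proposition \ref{engulf}, and fix $r$ with $\ell r<1/4$. Finally, apply Proposition \ref{holes} with $\delta$ small, and let $u_s$ be the resulting sections.

By properties (3) and (4) of that proposition, the $1$-jets of $J_se^{tu_s}$ and $J_s$ along $\Bd X$ differ by $O(\delta)$. The contact condition is $C^1$-open, so for small $\delta$ the structures $J_se^{tu_s}$, $t\in[0,1]$, are admissible. This is the second homotopy. It ends at $J_s'=J_se^{u_s}$, which is integrable outside the balls $B(p_i,r\delta)$, and in particular near $\Bd X$. So far, neither the forms $\omega_s$ nor the integrable members of the family have changed.

Using positive orthonormal frames at the points $p_i$, define
$$\theta_i\colon B^4(\ell)\to X,\qquad\theta_i(v)=\exp_{p_i}(r\delta v).$$
The images are disjoint and lie in $\Int X$, since $\ell r<1/4$. By property (3), for small $\delta$ we have $|\theta_i^*J_s'|\leq A$ and $|d(\theta_i^*J_s')|\leq C\delta\leq1/\ell$. So Proposition \ref{engulf} applies with $U=X$. The third homotopy is $(e_{s,t}^*\omega_s,\,e_{s,t}^*J_s')$. It ends at integrable structures, because $B(p_i,r\delta)\subset\theta_i(B^4)$.

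For the last assertion, notice that the contact structures $\xi_{J_{s,t}}$ form a family of piecewise smooth paths starting at $\xi$. Gray's theorem with parameters gives isotopies of $\Bd X$ that pull them back to $\xi$. We extend these isotopies to $X$ by means of a collar, and pull back the pairs.
\end{proof}

\begin{remark}\label{extend}
One often requires a complex structure on $X$ to extend to a larger complex surface. Our results hold with this definition as well. Indeed, pull-backs by embeddings preserve extendability. Moreover, before applying Gray's theorem, we can prolong the homotopy by pushing $X$ slightly into its interior, and then all the final structures are extendable.
\end{remark}

For part (3), we also have to move the balls symplectically into the given open set.

\begin{lemma}\label{move}
Let $\omega$ be a symplectic form on $X$ and let $U\subset X$ be a non-empty open set. There is $\alpha>0$ such that, for all small $\delta$, some symplectomorphism supported in $\Int X$ maps all the balls $B(p_i,\alpha\delta)$ into $U$.
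\end{lemma}

\begin{proof}
Extend $\omega$ slightly beyond $X$, and fix a compatible almost complex structure. Moser's argument, applied to the exponential maps, associates to each unitary frame $\mathfrak f$ at a point $x\in X$ a Darboux chart $j_{\mathfrak f}$ centered at $x$. These charts have a fixed radius and depend smoothly on $\mathfrak f$. By compactness, they are bi-Lipschitz with a common constant $M$. Put $a=2M^2\alpha\delta$. For small $\delta$,
$$B(x,\alpha\delta)\subset j_{\mathfrak f}(B^4(M\alpha\delta))\subset B(x,a).$$

A fixed closed ball in $U\cap\Int X$ contains at least $ca^{-4}$ points with mutual distances greater than $20a$, where $c>0$ is independent of $a$. Each $p_i$ is within distance $10a$ of at most one of them. Since $n=O(\delta^{-4})$, we can fix $\alpha$ so small that $ca^{-4}\geq2n$ and $10a<\delta$. Then there are points $q_1,\dots,q_n$ with $B(q_i,a)\subset U$, such that the $2n$ points $p_i,q_i$ have distance greater than $10a$ from each other and from $\Bd X$.

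Join $p_i$ to $q_i$ by a path that stays at distance at least $3a$ from $\Bd X$ and from the other $2n-2$ points, and lift it to a path of frames $\mathfrak f_t$. Since the ball is simply connected, the isotopy $j_{\mathfrak f_t}$ is generated by Hamiltonian functions. Cutting these off, we realize its restriction to $B^4(M\alpha\delta)$ by a Hamiltonian isotopy of $X$ supported within distance $a$ of the path. This takes $B(p_i,\alpha\delta)$ into $B(q_i,a)$, and fixes $B(p_j,a)$ and $B(q_j,a)$ for $j\neq i$. The composition of the $n$ resulting maps is the required symplectomorphism.
\end{proof}

\begin{proof}[Proof of Main Theorem]
(1) Consider a continuous map $s\mapsto J_s$ from $(K,\Bd K)$ to $(\cA(X,\xi),\cC(X,\xi))$. The forms $\omega_s(v,v')=g(J_sv,v')-g(v,J_sv')$ make it into a family of pairs. Lemma \ref{key} deforms it to a map into $\cC(X,\xi)$, keeping the image of $\Bd K$ in $\cC(X,\xi)$ at all times. This holds for balls $K$ of every dimension, including zero, so the inclusion is a weak homotopy equivalence.

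(2) Let $\mathcal P$ be the space of pairs $(\omega,J)$ with $d\omega=0$ and $J\in\cA(X,\xi)$. Pull-backs of closed forms are closed, so the same argument shows that $\cK(X,\xi)\to\mathcal P$ is a weak homotopy equivalence.

We check that the projection $\mathcal P\to\cS(X,\xi)$ is a homotopy equivalence. Given $\omega\in\cS(X,\xi)$, along $\Bd X$ we have the symplectically orthogonal splitting $TX=\xi\oplus\xi^\omega$. Choose, continuously in $\omega$, a metric on $X$ for which this splitting is orthogonal. Polar decomposition gives a compatible structure $J_\omega$ preserving $\xi$, and hence a section of the projection. If $(\omega,J)\in\mathcal P$, then $J=J_\omega e^u$ for a unique $u$. Since $e^u=-J_\omega J$ preserves $\xi$, so does $u$. Therefore $(\omega,J_\omega e^{tu})$ retracts $\mathcal P$ onto the section.

(3) By shrinking $U$, we may assume that it is connected. We follow the proof of Lemma \ref{key} for the single pair $(\omega,J_\omega)$, choosing $r$ so that in addition $\ell r<\alpha$, with $\alpha$ as in Lemma \ref{move}. After the second homotopy, we have an admissible $\omega$-compatible structure $J'$ and embeddings $\theta_i$ with images in $B(p_i,\alpha\delta)$.

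Let $h$ be the symplectomorphism of Lemma \ref{move}, and put $J=h_*J'$. This structure is compatible with $\omega$ and agrees with $J'$ near $\Bd X$. Moreover, $(h\circ\theta_i)^*J=\theta_i^*J'$. So Proposition \ref{engulf} applies to $J$, $U$ and the embeddings $h\circ\theta_i$. Let $e$ be the end of the resulting isotopy. Then $J$ is integrable on $e(X)$, where $(\omega,J)$ is thus a K\"ahler structure. Finally, $e^*J$ is joined to $J_\omega$ through admissible structures, and so its contact structure is isotopic to $\xi$ by Gray's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ot}]
We use Eliashberg's theorem \cite{El89} in the following form. On a closed connected oriented $3$-manifold, the inclusion of the space of contact structures with a fixed germ along an overtwisted disk, into the space of plane fields with the corresponding value at the center of the disk, is a weak homotopy equivalence. Notice also that $J\mapsto\xi_J$ is a Serre fibration from almost complex structures on $X$ to oriented plane fields on $\Bd X$. Indeed, the linear complex structures on oriented $\R^4$ fiber over the oriented planes of $\R^3$, with contractible fibers.

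It follows that every almost complex structure is homotopic to an admissible one with overtwisted boundary, and then to an integrable one by the Main Theorem. This proves surjectivity.

For injectivity, let $J_t$ be a path of almost complex structures whose ends are admissible, integrable and overtwisted on every boundary component. After an isotopy of $J_1$, the two contact structures agree near an overtwisted disk in each component. As $S^2$ is simply connected, the path $\xi_{J_t}$ is homotopic relative to its ends to one that is constant at the centers of these disks. By Eliashberg's theorem, it is then homotopic to a path of contact structures. Lifting the homotopy, we make all the $J_t$ admissible. Lemma \ref{key} now shows that $J_0$ and $J_1$ are deformation equivalent.

On $B^4$ there is a single homotopy class of almost complex structures, so every $\xi_J$ is homotopic to the standard positive contact structure. The only tight negative contact structure on $S^3$ is, up to isotopy, the mirror image of the standard one \cite{El92}, and the Hopf invariants of these two plane fields differ by one. Hence every admissible structure on $B^4$ has overtwisted boundary, and uniqueness follows. Finally, $\cA(B^4,\xi)$ is weakly equivalent to the space of maps $B^4\to S^2$ with fixed null-homotopic boundary values, that is, to $\Omega^4S^2$.
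\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Take a round Darboux ball $B_0$ in the given open set $W$. Apply part (3) of the Main Theorem to $X=Y-\Int B_0$, with the standard contact structure on $\Bd_-X=\Bd B_0$ and with $U=W\cap X$. Then $B=Y-\Int e(X)$ lies in $W$, and it is a smooth ball by the isotopy extension theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{puncture}]
Let $J_s$, $s\in[0,1]$, be a homotopy from $J_0$ to $J_1$. If there is a common K\"ahler form $\omega$, we take the homotopy to be $\omega$-compatible and put $\omega_s=\omega$. Otherwise, we choose any family of compatible $2$-forms $\omega_s$. By rescaling and by Lemma \ref{convex} with $t=0$, a small round ball $B$ is strictly pseudoconvex for all the $J_s$. So they are admissible on $Y-\Int B$, and Lemma \ref{key} applies. The three paths $J_{0,t}$, $J_{s,1}$ and $J_{1,1-t}$ together form the required deformation. When $\omega_s=\omega$, the accompanying forms are closed, and hence they are K\"ahler forms.
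\end{proof}

\end{document}
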